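\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,a4wide}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\Hg}{\mathscr{H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\title{Discrete Hilbert transforms on arbitrary sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The map $(a_n)\mapsto\sum_n a_nv_n/(z-\gamma_n)$ is considered for an arbitrary sequence of distinct complex numbers $\gamma_n$ and arbitrary positive weights $v_n$. Its boundedness from $\ell^2_v$ to $L^2(\mu)$ is characterized by a condition of Muckenhoupt type and two testing conditions on squares. This removes the hypothesis of exponential growth from a theorem of Belov, Mengestie, and Seip. The result is deduced from a two weight $T1$ theorem for the Cauchy transform, valid for every pair of locally finite measures in the plane, with no energy condition and no restriction on the supports. As a consequence, Carleson measures and Bessel sequences of reproducing kernels are described in all Cauchy--de Branges spaces.
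\end{abstract}
\maketitle

\section{Introduction and main results}

The subject of this paper is the boundedness problem for discrete Hilbert transforms in the complex plane. It was raised for general sequences by Belov, Mengestie, and Seip \cite{BMS}, who solved it for sequences of at least exponential growth. We solve it here with no assumption on the sequence, by proving a two weight theorem for the Cauchy transform in which both measures are arbitrary.

Let $\Gamma=(\gamma_n)$ be a sequence of distinct complex numbers and $v=(v_n)$ a sequence of positive numbers. Write $\ell^2_v$ for the space of sequences $a=(a_n)$ with $\|a\|_v^2=\sum|a_n|^2v_n<\infty$. For such $a$, the series
\[
H_{(\Gamma,v)}a(z)=\sum_n\frac{a_nv_n}{z-\gamma_n}
\]
converges absolutely on the set
\[
(\Gamma,v)^*=\Big\{z\in\CC:\ \sum_n\frac{v_n}{|z-\gamma_n|^2}<\infty\Big\},
\]
which we assume to be nonempty. The problem is to find the measures $\mu$ on this set for which $H_{(\Gamma,v)}$ is bounded from $\ell^2_v$ to $L^2(\mu)$.

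By a \emph{square} we mean a set $Q=[x,x+\ell)\times[y,y+\ell)$. Its side is $\ell(Q)$, its center is $c_Q$, and $3Q$ is the concentric square of side $3\ell(Q)$. For nonnegative Borel measures $\sigma$ and $\mu$ on $\CC$, we define the Muckenhoupt constant $\cA=\cA(\sigma,\mu)$ by
\begin{equation}\label{A2}
\cA^2=\sup_Q\left(\sigma(Q)\int_{\CC\setminus3Q}\frac{d\mu(z)}{|z-c_Q|^2}
+\mu(Q)\int_{\CC\setminus3Q}\frac{d\sigma(\zeta)}{|\zeta-c_Q|^2}\right).
\end{equation}

\begin{theorem}\label{th1}
Let $\mu$ be a nonnegative Borel measure on $(\Gamma,v)^*$, and set $\sigma=\sum_nv_n\delta_{\gamma_n}$. Then $H_{(\Gamma,v)}$ is bounded from $\ell^2_v$ to $L^2(\mu)$ if and only if $\cA(\sigma,\mu)<\infty$ and there is a constant $B\ge0$ such that
\begin{equation}\label{test}
\int_Q\bigg|\sum_{\gamma_n\in Q}\frac{v_n}{z-\gamma_n}\bigg|^2d\mu(z)\le B^2\sum_{\gamma_n\in Q}v_n
\end{equation}
and
\begin{equation}\label{dualtest}
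\sum_{\gamma_n\in Q}v_n\bigg|\int_Q\frac{d\mu(z)}{z-\gamma_n}\bigg|^2\le B^2\mu(Q)
\end{equation}
for every square $Q$. If $B$ is the least such constant, then the norm of $H_{(\Gamma,v)}$ is comparable to $\cA+B$, with absolute constants.
\end{theorem}

We will see that the integrals in \eqref{dualtest} converge absolutely when $\cA<\infty$. Theorem~1.1 of \cite{BMS} deals with the case $\inf_n|\gamma_{n+1}|/|\gamma_n|>1$. The two conditions found there are consequences of $\cA<\infty$, so for such sequences \eqref{test} and \eqref{dualtest} are redundant. For general measures, conditions of Muckenhoupt type are insufficient already on the line \cite{NV}. On the other hand, the Muckenhoupt condition may be absorbed in the testing conditions.

\begin{corollary}\label{global}
The map $H_{(\Gamma,v)}$ is bounded from $\ell^2_v$ to $L^2(\mu)$ if and only if there is a constant $B$ such that, for every square $Q$, \eqref{test} holds with the outer integral taken over $\CC$ and \eqref{dualtest} holds with the sum taken over all $n$.
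\end{corollary}

Discreteness of $\sigma$ plays almost no role in the proof. Let $\sigma$ and $\mu$ be any locally finite nonnegative Borel measures on $\CC$, possibly with common point masses. For $0<\eps<R<\infty$, set
\[
C_{\eps,R}f(z)=\int_{\eps<|z-\zeta|\le R}\frac{f(\zeta)\,d\sigma(\zeta)}{z-\zeta}.
\]
Given an integral operator $Tf(z)=\int K(z,\zeta)f(\zeta)\,d\sigma(\zeta)$, we write $\|T\|$ for its norm from $L^2(\sigma)$ to $L^2(\mu)$ and put $T^*g(\zeta)=\int\overline{K(z,\zeta)}g(z)\,d\mu(z)$. The \emph{testing constant} $\cT(T)$ is the least number $\cT$ such that
\begin{equation}\label{gentest}
\int_Q|T\one_Q|^2d\mu\le\cT^2\sigma(Q)\quad\text{and}\quad
\int_Q|T^*\one_Q|^2d\sigma\le\cT^2\mu(Q)
\end{equation}
for every square $Q$.

\begin{theorem}\label{th2}
For every pair of locally finite measures $\sigma$ and $\mu$ on $\CC$,
\[
\sup_{\eps,R}\|C_{\eps,R}\|\simeq\cA(\sigma,\mu)+\sup_{\eps,R}\cT(C_{\eps,R}),
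\]
with absolute constants.
\end{theorem}

When both measures live on a line, this is the conjecture of Nazarov, Treil, and Volberg. It was proved by Lacey, Sawyer, Shen, and Uriarte-Tuero \cite{LSSU} and Lacey \cite{L}, and Hyt\"onen \cite{H} removed the restriction on common point masses. Lacey, Sawyer, Shen, Uriarte-Tuero, and Wick \cite{LSSUW} treated the case when one measure lives on a line or a circle. Sawyer, Shen, and Uriarte-Tuero \cite{SSUcurve} allowed one measure to live on a compact $C^{1,\delta}$ curve, and Li, Shen, Sawyer, and Wick \cite{LSSW} recently extended this to $C^{1,\mathrm{Dini}}$ curves.

For measures with unrestricted supports, the known theorems require side conditions, such as the energy conditions or a dispersion condition on the measures; see \cite{SSU} and the references there. The results on lines and curves all depend on recovering the energy conditions from the testing conditions, and the inequality that makes this possible fails in the plane \cite{SSUfail}. Theorem~\ref{th2} confirms the general $T1$ conjecture \cite[Conjecture~2]{SSU} for the Cauchy transform.

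Our proof makes no use of energy, nor of any positivity property of the kernel. It gives the following more general statement.

\begin{theorem}\label{th3}
Let $K$ be a $C^1$ function on $\CC\times\CC$ such that
\begin{equation}\label{CZ}
|K(z,\zeta)|\le|z-\zeta|^{-1}\quad\text{and}\quad|\nabla K(z,\zeta)|\le|z-\zeta|^{-2}.
\end{equation}
Suppose that, for some $0<a<b<\infty$, $K$ vanishes unless $a\le|z-\zeta|\le b$. Then the operator $T$ with kernel $K$ satisfies $\|T\|\le C(\cA+\cT(T))$, where $C$ is an absolute constant.
\end{theorem}

The first part of the proof, in Section~\ref{dyadic}, reduces matters to a triangular dyadic operator. It uses random grids, good squares, and probabilistic surgery, and these ideas, like the use of stopping squares later on, are due to Nazarov, Treil, and Volberg \cite{NTV2,NTV3}. The new arguments are in Section~\ref{triangular}. Lemma~\ref{telescope} takes the place of Lacey's estimate \cite{L} for the stopping form. We apply the convex function known from the Bellman function proof of the Carleson embedding theorem (cf.\ \cite{NTV1}) to a process that is only approximately a martingale, and we show that the tails in \eqref{A2} make the errors summable. Lemma~\ref{cross} takes the place of the functional energy inequality of \cite{LSSU}; it is related to the dual Poisson testing condition verified there. Both lemmas use that the second bound in \eqref{CZ} is the square of the first. We therefore make no claim about the part of the conjecture in \cite{SSU} that concerns kernels of size $|x-y|^{-d}$ with $d>1$.

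We write $X\lesssim Y$ if $X\le CY$ with an absolute constant $C$, and $X\simeq Y$ if the reverse estimate holds as well. Norms and inner products without subscripts are those of $L^2(\sigma)$ or $L^2(\mu)$, as determined by the context.

\section{Carleson measures and systems of reproducing kernels}

Suppose in this section that $|\gamma_n|\to\infty$, so that $(\Gamma,v)^*=\CC\setminus\Gamma$. Let $A$ be an entire function whose zeros are simple and coincide with $\Gamma$. The entire functions $A\,H_{(\Gamma,v)}a$, with norm $\|a\|_v$, form a Hilbert space $\Hg$. Such spaces were considered in \cite{BMS} and are called Cauchy--de Branges spaces in \cite{ABB}. For real $\Gamma$ they are essentially de Branges spaces, and their Carleson measures are then described in \cite{LSSUW}.

A locally finite measure $m$ is a \emph{Carleson measure} for $\Hg$ if $\Hg$ embeds boundedly into $L^2(m)$. The value of $A\,H_{(\Gamma,v)}a$ at $\gamma_n$ is $A'(\gamma_n)a_nv_n$. By treating the restrictions of $m$ to $\Gamma$ and to $\CC\setminus\Gamma$ separately, we obtain the following.

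\begin{corollary}
The measure $m$ is a Carleson measure for $\Hg$ if and only if
\[
\sup_n\, m(\{\gamma_n\})\,v_n|A'(\gamma_n)|^2<\infty
\]
and $d\mu=|A|^2dm$ satisfies the conditions of Theorem~\ref{th1}.
\end{corollary}

Next let $\Lambda=(\lambda_j)$ be a sequence in $\CC\setminus\Gamma$, let $k_j$ be the normalized reproducing kernel of $\Hg$ at $\lambda_j$, and set $w_j=(\sum_nv_n|\lambda_j-\gamma_n|^{-2})^{-1}$.

\begin{corollary}
The following are equivalent:
\begin{itemize}
\item[(i)] $(k_j)$ is a Bessel sequence in $\Hg$;
\item[(ii)] $(k_j)$ is a finite union of Riesz basic sequences;
\item[(iii)] $\mu=\sum_jw_j\delta_{\lambda_j}$ satisfies the conditions of Theorem~\ref{th1}.
\end{itemize}
\end{corollary}

Indeed, $|\langle A\,H_{(\Gamma,v)}a,k_j\rangle_{\Hg}|^2=w_j|H_{(\Gamma,v)}a(\lambda_j)|^2$, which gives the equivalence of (i) and (iii). Plainly (ii) implies (i). The converse holds for every sequence of unit vectors: this is the Feichtinger conjecture, now a theorem by \cite{MSS} and \cite{CCLV}.

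Theorem~1.3 of \cite{BMS} reduces the question of whether $(k_j)$ is a Riesz basis to a uniqueness property of $\Lambda$ and the boundedness of two discrete Hilbert transforms. Theorem~\ref{th1} now applies to both of these transforms, whatever the geometry of $\Gamma$ and $\Lambda$.

\section{The boundedness problem}

In this section, we deduce Theorems~\ref{th1} and~\ref{th2} from Theorem~\ref{th3}.

\subsection{The Muckenhoupt condition}
For a square $Q$, set
\[
p(Q)=\int_{\CC\setminus Q}\frac{d\sigma(\zeta)}{(\ell(Q)+|\zeta-c_Q|)^2}.
\]
Estimates of the following kind are well known; cf.\ \cite{SSU,LSSW}.

\begin{lemma}\label{onescale}
Let $\sigma$ and $\mu$ be locally finite. For every $t>0$,
\begin{equation}\label{poisson}
\iint_{z\ne\zeta}\frac{t\,|f(\zeta)g(z)|}{(t+|z-\zeta|)^2}\,d\sigma(\zeta)\,d\mu(z)\lesssim\cA\|f\|\,\|g\|,
\end{equation}
and for every square $Q$,
\begin{equation}\label{tail}
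\mu(Q)p(Q)\lesssim\cA^2.
\end{equation}
\end{lemma}

\begin{proof}
Given $\rho>0$, tile the plane by squares $Q$ of side $\rho/4$. If $z\in Q$ and $\rho\le|z-\zeta|<2\rho$, then $\zeta$ lies in $E_Q=\{\zeta\notin3Q:|\zeta-c_Q|<3\rho\}$. The sets $E_Q$ have bounded overlap, and $\mu(Q)\sigma(E_Q)\le9\rho^2\cA^2$. The Cauchy--Schwarz inequality therefore gives
\[
\iint_{\rho\le|z-\zeta|<2\rho}|f(\zeta)g(z)|\,d\sigma\,d\mu\lesssim\rho\,\cA\|f\|\,\|g\|.
\]
Using this for $\rho=2^jt$, $j\in\mathbb Z$, we obtain \eqref{poisson}. The choice $t=\ell(Q)$, $f=\one_{3Q\setminus Q}$, $g=\one_Q$ yields $\mu(Q)\sigma(3Q\setminus Q)\lesssim\cA^2\ell(Q)^2$. Together with \eqref{A2}, this proves \eqref{tail}.
\end{proof}

In particular, a kernel that is $O(1/t)$ and vanishes unless $0<|z-\zeta|\le3t$ defines an operator of norm $O(\cA)$.

\subsection{Proof of Theorem~\ref{th2}}
Let $\cN=\sup\|C_{\eps,R}\|$. Clearly $\cT(C_{\eps,R})\le\cN$. If $\zeta\in Q$ and $z\notin3Q$, then $|\zeta-c_Q|\le|z-c_Q|/2$, and so $\re[(z-c_Q)/(z-\zeta)]\ge2/3$. Hence
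\begin{equation}\label{lower}
\bigg|\int_Q\frac{d\sigma(\zeta)}{z-\zeta}\bigg|\ge\frac{2\sigma(Q)}{3|z-c_Q|},\qquad z\notin3Q.
\end{equation}
We apply $C_{\eps,R}$ to $\one_Q$, with $\eps<\ell(Q)$, and let $R\to\infty$. By \eqref{lower} and Fatou's lemma, the first term in \eqref{A2} is $O(\cN^2)$. The second term is estimated in the same way by means of the adjoint.

Conversely, fix a smooth increasing function $\chi$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and let $T$ have the kernel
\[
\frac{\chi(|z-\zeta|/\eps)-\chi(|z-\zeta|/R)}{z-\zeta}.
\]
This kernel is a fixed multiple of one that satisfies \eqref{CZ}. By Lemma~\ref{onescale}, $\|T-C_{\eps,R}\|\lesssim\cA$. Theorem~\ref{th3} now gives $\|C_{\eps,R}\|\lesssim\cA+\cT(T)\lesssim\cA+\cT(C_{\eps,R})$. \qed

\subsection{Proof of Theorem~\ref{th1} and Corollary~\ref{global}}
Since $(\Gamma,v)^*$ is nonempty, $\sigma$ is locally finite, and $\int_Q|z-\zeta|^{-1}d\sigma(\zeta)<\infty$ for $z\in(\Gamma,v)^*$. Note also that $\mu(\Gamma)=0$. If the first term in \eqref{A2} is bounded, then we may let $Q$ shrink to $\gamma_n$ and find that
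\begin{equation}\label{point}
\int_\CC\frac{d\mu(z)}{|z-\gamma_n|^2}<\infty.
\end{equation}
Thus $\mu$ is locally finite and the integrals in \eqref{dualtest} converge absolutely.

\begin{proof}[Proof of the necessity]
Suppose $H_{(\Gamma,v)}$ is bounded. Applying it to a sequence with one nonzero entry, we get \eqref{point}. Applying it and its adjoint to $\one_Q$, we get the two inequalities of Corollary~\ref{global}, with $B$ equal to the norm. These inequalities imply \eqref{test} and \eqref{dualtest}. By \eqref{lower} and its counterpart for $\mu$, they also imply $\cA\lesssim B$. In particular, the corollary follows from the theorem.
\end{proof}

\begin{proof}[Proof of the sufficiency]
Let $H$ be the operator with kernel $1/(z-\zeta)$, and let $H_\eps$ be the operator obtained by restricting this kernel to $|z-\zeta|>\eps$. We claim that
\begin{equation}\label{trunc}
\|\one_QH_\eps\one_Q\|\lesssim(\cA+B)\,\sigma(Q)^{1/2}
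\end{equation}
for all $Q$ and $\eps$. If $\ell(Q)\le2\eps$, this follows from Lemma~\ref{onescale}. We may therefore assume that $Q=[0,\ell)^2$ with $\ell>2\eps$.

For $x\in[-\eps,\ell]$ and $a\in[\eps,2\eps]$, let $I(x,a)$ be the translate of $[x,x+a)$ that is contained in $[0,\ell)$ and is nearest to $[x,x+a)$. The squares $S=I(x_1,a)\times I(x_2,a)$ lie in $Q$. We equip this family of squares with the measure $d\nu=\eps^{-3}dx_1\,dx_2\,da$.

For $y\in[0,\ell)$, the set of $x$ with $y\in I(x,a)$ contains $(y-\eps,y]$ and is contained in $[y-3\eps,y+2\eps]$. Hence $\rho(z)=\nu\{S:z\in S\}$ satisfies $1\le\rho\le25$ on $Q$. Suppose next that $z\in S$ and $\zeta\in Q\setminus S$. Then, for $i=1$ or $2$, one of the numbers $x_i$, $x_i+a$, $a$, $\ell-a$ lies between the $i$th coordinates of $z$ and $\zeta$. It follows that
\[
\theta(z,\zeta):=\rho(z)^{-1}\nu\{S:z\in S,\ \zeta\notin S\}\lesssim|z-\zeta|/\eps,\qquad z,\zeta\in Q.
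\]
Moreover, $0\le\theta\le1$, and $\theta=1$ when $|z-\zeta|>3\eps$. For $z\in Q\cap(\Gamma,v)^*$, Fubini's theorem gives
\[
\int_Q\frac{\theta(z,\zeta)}{z-\zeta}\,d\sigma(\zeta)
=H\one_Q(z)-\frac1{\rho(z)}\int\one_S(z)H\one_S(z)\,d\nu(S).
\]
By Lemma~\ref{onescale}, the left-hand side differs from $H_\eps\one_Q$ by a function whose norm in $L^2(Q,\mu)$ is $O(\cA\,\sigma(Q)^{1/2})$. The first term on the right is controlled by \eqref{test}. By the Cauchy--Schwarz inequality and \eqref{test}, the squared norm of the second term is at most
\[
\int\|\one_SH\one_S\|^2d\nu(S)\le B^2\int\sigma(S)\,d\nu(S)\le25B^2\sigma(Q).
\]
This proves \eqref{trunc}. The same argument applies with $\sigma$ and $\mu$ interchanged.

Since $C_{\eps,R}=H_\eps-H_R$, Theorem~\ref{th2} shows that $\|C_{\eps,R}\|\lesssim\cA+B$. For $a\in\ell^2_v=L^2(\sigma)$, we have $C_{\eps,R}a\to H_{(\Gamma,v)}a$ pointwise on $(\Gamma,v)^*$ as $\eps\to0$ and $R\to\infty$. Fatou's lemma completes the proof.
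\end{proof}

\section{Proof of Theorem~\ref{th3}}\label{dyadic}

If $\sigma$ is multiplied by $c>0$, then $\cA$, $\cT(T)$, and $\|T\|$ are multiplied by $\sqrt c$. From now on we may therefore assume that
\[
\cA\le1\quad\text{and}\quad\cT(T)\le1.
\]
The number $N=\|T\|$ is finite by Lemma~\ref{onescale}, and we have to show that $N\lesssim1$.

\subsection{Random grids}
Let $\omega_j$, $j\in\mathbb Z$, be independent and uniformly distributed in $\{0,1,i,1+i\}$. A random grid is obtained by translating each standard dyadic square of side $2^k$ by $\sum_{j<k}2^j\omega_j$. Its squares of a given side form a uniformly distributed translate of the standard tiling. Almost surely, every bounded set is contained in a square of the grid, and we consider only grids with this property.

We take two independent grids, $\sD$ for $\sigma$ and $\sD'$ for $\mu$. The parent of $I\in\sD$ is denoted by $\widehat I$, and $\ch(L)$ is the set of children of $L$ that have positive $\sigma$-measure. If $\sigma(I)>0$, then $f_I$ is the $\sigma$-average of $f$ over $I$ and $d_I=f_I-f_{\widehat I}$; otherwise $d_I=0$. The martingale differences
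\[
\Delta_Lf=\sum_{I\in\ch(L)}d_I\one_I,\qquad L\in\sD,
\]
define mutually orthogonal projections in $L^2(\sigma)$. The projections $\Delta_J$, $J\in\sD'$, in $L^2(\mu)$ are defined in the same way.

Suppose $h$ is bounded, has compact support, and vanishes near $J\in\sD'$. Since $\Delta_Jg$ has mean zero, \eqref{CZ} gives
\begin{equation}\label{smooth1}
|\langle Th,\Delta_Jg\rangle|\lesssim\ell(J)\iint\frac{|h(\zeta)\Delta_Jg(z)|}{\dist(\zeta,J)^2}\,d\sigma(\zeta)\,d\mu(z),
\end{equation}
and consequently
\begin{equation}\label{smooth2}
\|\Delta_JTh\|\lesssim\ell(J)\mu(J)^{1/2}\int\frac{|h(\zeta)|}{\dist(\zeta,J)^2}\,d\sigma(\zeta).
\end{equation}

Fix an integer $r\ge4$. We call $J\in\sD'$ \emph{good} if
\[
\dist(J,\partial I)\ge\ell(J)^{1/4}\ell(I)^{3/4}\quad\text{for all }I\in\sD\text{ with }\ell(I)\ge2^r\ell(J),
\]
and \emph{bad} otherwise. Good squares of $\sD$ are defined symmetrically. Given $\sD'$, the probability that $J$ is bad is $\lesssim\sum_{s\ge r}2^{-s/4}\lesssim2^{-r/4}$.

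For $I\in\sD$, let $\sJ(I)$ be the set of good $J\in\sD'$ with $J\subset I$ and $\ell(J)\le2^{-r}\ell(I)$, and put
\[
P_I=\sum_{J\in\sJ(I)}\Delta_J.
\]
The following estimate will be proved in Section~\ref{triangular}.

\begin{proposition}\label{main}
If $f$ is a finite sum of martingale differences with respect to $\sD$, then
\[
\Big\|\sum_{I\in\sD}d_IP_IT\one_I\Big\|\lesssim\|f\|.
\]
\end{proposition}

\subsection{Reduction to good squares}
Bounded functions with compact support and mean zero are dense in $L^2(\sigma)$ if $\sigma(\CC)=\infty$. If $\sigma(\CC)<\infty$, they are dense in the orthogonal complement of the constants, and $\|T1\|\le\sigma(\CC)^{1/2}$ by \eqref{gentest} and Fatou's lemma. The same remarks apply to $\mu$ and $T^*$. Hence
\begin{equation}\label{meanzero}
N\le2+\sup|\langle Tf,g\rangle|,
\end{equation}
where the supremum is over bounded $f$ and $g$ with compact support, mean zero, and norm one.

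Fix such $f$ and $g$. Then $f=\sum_I\Delta_If$ and $g=\sum_J\Delta_Jg$. Let $f_{\rm bad}$ and $g_{\rm bad}$ be the parts of these sums that come from bad squares. By the independence of the grids,
\begin{equation}\label{bad}
\mathbb E\big(\|f_{\rm bad}\|+\|g_{\rm bad}\|\big)\lesssim2^{-r/8}.
\end{equation}
The good parts are limits in norm of finite sums, and $T$ is bounded. It will therefore suffice to estimate
\[
\sum_{I,J}\langle T\Delta_If,\Delta_Jg\rangle
\]
uniformly when $I$ and $J$ range over finite sets of good squares. We say that $I$ and $J$ are \emph{close} if $2^{-r}\le\ell(J)/\ell(I)\le2^r$ and $\dist(I,J)\le\max(\ell(I),\ell(J))$. Below, $C_r$ denotes constants that depend only on $r$.

\subsection{Pairs that are not close}
By symmetry, we consider only pairs with $\ell(J)=2^{-s}\ell(I)$ and $s\ge0$. If $J\subset I$, then $s>r$, and by goodness $J$ lies in a child $I_J$ of $I$. In this case we put $h_{I,J}=\one_{I\setminus I_J}\Delta_If$, and otherwise we put $h_{I,J}=\Delta_If$.

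If $h_{I,J}(\zeta)\ne0$, then $\dist(\zeta,J)\ge2^{-s/4}\ell(I)/2$. For $s\le r$ this holds because the pair is not close, and for $s>r$ because $J$ is good. Hence
\[
\dist(\zeta,J)\gtrsim2^{-s/4}(\ell(I)+|z-\zeta|),\qquad z\in J,
\]
and \eqref{smooth1} gives
\[
|\langle Th_{I,J},\Delta_Jg\rangle|\lesssim2^{-s/2}\iint_{z\ne\zeta}\frac{\ell(I)\,|\Delta_If(\zeta)\Delta_Jg(z)|}{(\ell(I)+|z-\zeta|)^2}\,d\sigma\,d\mu.
\]
Squares of equal side in one grid are disjoint. By \eqref{poisson}, the sum over the pairs with $\ell(I)=2^k$ and a fixed $s$ is therefore
\[
\lesssim2^{-s/2}\Big(\sum_{\ell(I)=2^k}\|\Delta_If\|^2\Big)^{1/2}\Big(\sum_{\ell(J)=2^{k-s}}\|\Delta_Jg\|^2\Big)^{1/2}.
\]
The sum of these bounds over $k$ and $s$ is $O(1)$.

What remains is the sum of $\langle T(\one_{I_J}\Delta_If),\Delta_Jg\rangle$ over the pairs with $J\subset I$. It equals $\langle\sum_Id_IP_IT\one_I,g\rangle$, with $f$ and $g$ replaced by the finite sums under consideration. It is thus $O(1)$ by Proposition~\ref{main}.

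\subsection{Close pairs}
Let $0<\kappa<1$. Given a close pair, write $\phi=\Delta_If$, $\psi=\Delta_Jg$, and $t=\kappa\ell(I)$. Take an auxiliary tiling by squares $S$ of side $t$, translated uniformly at random. The probability $\theta(z,\zeta)$ that $z$ and $\zeta$ lie in different tiles is at most $2|z-\zeta|/t$. We have
\[
\langle T\phi,\psi\rangle=\iint\theta(z,\zeta)K(z,\zeta)\phi(\zeta)\overline{\psi(z)}\,d\sigma\,d\mu
+\mathbb E\sum_S\langle T(\one_S\phi),\one_S\psi\rangle,
\]
where the expectation refers to the tiling. Since $|\theta K|\le2/t$, \eqref{poisson} shows that the integral is at most $C_r\kappa^{-1}\|\phi\|\,\|\psi\|$ in modulus.

For a dyadic length $\ell$, let $\Omega(\ell)$ be the set of points within distance $2^{r+1}\kappa\ell$ of the boundary of some square in $\sD$ of side $2^{-r-1}\ell$. Define $\Omega'(\ell)$ in the same way using $\sD'$. If $\phi$ is not constant on $S$, then $S$ meets the boundary of a child of $I$, and so $S\subset\Omega(\ell(J))$. Similarly, if $\psi$ is not constant on $S$, then $S\subset\Omega'(\ell(I))$. We use \eqref{gentest} for the tiles on which both functions are constant, and the bound $N$ for the other tiles. This gives
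\[
\sum_S|\langle T(\one_S\phi),\one_S\psi\rangle|\le\|\phi\|\,\|\psi\|
+N\|\phi\|\,\|\one_{\Omega(\ell(J))}\psi\|+N\|\one_{\Omega'(\ell(I))}\phi\|\,\|\psi\|.
\]
Each square is close to at most $C_r$ squares of the other grid. The close pairs therefore contribute at most $C_r(\kappa^{-1}+Nb)$, where
\[
b^2=\sum_{I\in\sD}\|\one_{\Omega'(\ell(I))}\Delta_If\|^2+\sum_{J\in\sD'}\|\one_{\Omega(\ell(J))}\Delta_Jg\|^2.
\]
A given point lies in $\Omega(\ell)$ with probability at most $C_r\kappa$, and the same is true of $\Omega'(\ell)$. By the independence of the grids, $\mathbb Eb^2\le C_r\kappa$.

\subsection{Conclusion}
We have shown that
\[
|\langle Tf,g\rangle|\le C_r\kappa^{-1}+N\big(\|f_{\rm bad}\|+\|g_{\rm bad}\|+C_rb\big).
\]
Taking expectations and using \eqref{meanzero} and \eqref{bad}, we get
\[
N\le2+C_r\kappa^{-1}+\big(C2^{-r/8}+C_r\kappa^{1/2}\big)N
\]
with an absolute constant $C$. We choose first $r$ and then $\kappa$ so that the factor in front of $N$ is at most $1/2$. Since $N$ is finite, it follows that $N\lesssim1$. \qed

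\section{The triangular estimate}\label{triangular}

It remains to prove Proposition~\ref{main}. The grids and $r$ are now fixed. The projections $P_I$ increase with $I$, they are orthogonal for disjoint squares, and $\|P_Ih\|\le\|\one_Ih\|$. We write $P_I=\sum_{s\ge r}P_I^s$, where $P_I^s$ is the sum of $\Delta_J$ over those $J\in\sJ(I)$ for which $\ell(J)=2^{-s}\ell(I)$. For fixed $s$, the projections $P_I^s$, $I\in\sD$, are mutually orthogonal.

For such a square $J$ and $\zeta\notin I$, goodness gives $\dist(\zeta,J)\ge2^{-s/4}\ell(I)\ge8\ell(J)$. Hence
\begin{equation}\label{gooddist}
\dist(\zeta,J)\gtrsim2^{-s/4}(\ell(I)+|\zeta-c_I|).
\end{equation}
By \eqref{smooth2}, we then have
\begin{equation}\label{depth}
\|P_I^sT\one_E\|\lesssim2^{-s/2}\ell(I)\mu(I)^{1/2}\int_E\frac{d\sigma(\zeta)}{(\ell(I)+|\zeta-c_I|)^2}
\end{equation}
for every bounded Borel set $E$ disjoint from $I$.

\subsection{A telescoping argument}
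By a \emph{tree with top} $F$ we mean a finite family $\sC\subset\sD$ of subsquares of $F$, all of positive $\sigma$-measure, that contains $F$ and the parent of each of its other members.

\begin{lemma}\label{telescope}
Let $\sC$ be a tree with top $F$. Suppose that the functions $U_I=P_IT\one_{F\setminus I}$ satisfy $\|U_I\|^2\le9\sigma(I)$ for all $I\in\sC$. Then
\[
\Big\|\sum_{I\in\sC\setminus\{F\}}d_IU_I\Big\|^2\lesssim\sum_{L\in\sC}\|\Delta_Lf\|^2.
\]
\end{lemma}

\begin{proof}
We redefine $U_I$ to be $0$ for $I\notin\sC$. Fix $g\in L^2(\mu)$ of norm one, and set $M_I=\langle U_I,g\rangle$. For $L\in\sC$, put $m_L=M_L/\sigma(L)$. We will show that
\begin{equation}\label{variance}
\sum_{L\in\sC}\ \sum_{I\in\ch(L)}\frac{|M_I-m_L\sigma(I)|^2}{\sigma(I)}\lesssim1.
\end{equation}
This suffices. Indeed, $\sum_{I\in\ch(L)}d_I\sigma(I)=0$, and so
\[
\sum_{I\in\sC\setminus\{F\}}d_IM_I=\sum_{L\in\sC}\ \sum_{I\in\ch(L)}d_I\big(M_I-m_L\sigma(I)\big).
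\]
Since $\sum_{I\in\ch(L)}|d_I|^2\sigma(I)=\|\Delta_Lf\|^2$, the lemma then follows from the Cauchy--Schwarz inequality.

\emph{Step 1: A recursion.} For $L\in\sC$, define
\[
\Pi_L=P_L-\sum_{I\in\ch(L)\cap\sC}P_I\quad\text{and}\quad
\Psi_L=\sum_{I\in\ch(L)\cap\sC}P_IT\one_{L\setminus I}.
\]
The $\Pi_L$ are mutually orthogonal projections. Since $\one_{F\setminus I}=\one_{F\setminus L}+\one_{L\setminus I}$, we have
\[
\sum_{I\in\ch(L)}U_I=U_L-\Pi_LU_L+\Psi_L.
\]
The terms on the left are mutually orthogonal. It follows that
\begin{align}
\sum_{I\in\ch(L)}M_I-M_L&=-\langle\Pi_LU_L,\Pi_Lg\rangle+\langle\Psi_L,g\rangle,\label{rec1}\\
\sum_{I\in\ch(L)}\|U_I\|^2-\|U_L\|^2&=-\|\Pi_LU_L\|^2+\rho_L,\label{rec2}
\end{align}
where $|\rho_L|\le2\|U_L\|\,\|\Psi_L\|+\|\Psi_L\|^2$.

\emph{Step 2: The errors are summable.} We claim that
\begin{equation}\label{errors}
\sum_{L\in\sC}\Big(|m_L|\,|\langle\Psi_L,g\rangle|+|m_L|^2|\rho_L|\Big)\lesssim1.
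\end{equation}
Define $\eta_L\ge0$ by
\[
\eta_L^2=\ell(L)^{-2}\sum_{I\in\ch(L)}\mu(I)\sigma(L\setminus I).
\]
By \eqref{tail}, applied to the children of $L$, we have $\eta_L\lesssim1$. Applying \eqref{depth} to these children, we get
\begin{equation}\label{Psi}
\|P_L^s\Psi_L\|^2\lesssim2^{-s}\ell(L)^{-2}\sum_{I\in\ch(L)}\mu(I)\sigma(L\setminus I)^2\le2^{-s}\eta_L^2\sigma(L).
\end{equation}
In particular, $\|\Psi_L\|\lesssim\eta_L\sigma(L)^{1/2}$, and hence $|\rho_L|\lesssim\eta_L\sigma(L)$.

The main observation is that $U_L$ can have large components at deep scales only when $\eta_L$ is small. Indeed, $\eta_L\le(\sigma(L)\mu(L))^{1/2}/\ell(L)$, so \eqref{depth} and \eqref{tail} give
\[
\eta_L\|P_L^sU_L\|\lesssim2^{-s/2}\sigma(L)^{1/2}\mu(L)p(L)\lesssim2^{-s/2}\sigma(L)^{1/2}.
\]
We take the geometric mean of this estimate and the bound $\|P_L^sU_L\|\le3\sigma(L)^{1/2}$, obtaining
\begin{equation}\label{U}
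\eta_L^{1/2}\|P_L^sU_L\|\lesssim2^{-s/4}\sigma(L)^{1/2}.
\end{equation}
Now set $G_L=\sum_{s\ge r}2^{-s/4}\|P_L^sg\|$. Then
\[
\sum_LG_L^2\lesssim\sum_{s\ge r}2^{-s/4}\sum_L\|P_L^sg\|^2\lesssim1.
\]
By \eqref{U} and \eqref{Psi},
\[
\eta_L^{1/2}|m_L|\lesssim\sigma(L)^{-1/2}G_L\quad\text{and}\quad
|\langle\Psi_L,g\rangle|\lesssim\eta_L\sigma(L)^{1/2}G_L.
\]
Thus the term in \eqref{errors} corresponding to $L$ is $O(G_L^2)$, and the claim follows.

\emph{Step 3: Telescoping.} Let $\tau$ be $0$ or $1$, and put
\[
n_I=\sigma(I)+\tau\|U_I\|^2\quad\text{and}\quad\beta_L=M_L/n_L.
\]
For $L\in\sC$, we have $|m_L|/10\le|\beta_L|\le|m_L|$. Expanding the squares, with all sums taken over $I\in\ch(L)$, we find that
\begin{align*}
\sum_I\frac{|M_I-\beta_Ln_I|^2}{n_I}
={}&\Big(\sum_I\frac{|M_I|^2}{n_I}-\frac{|M_L|^2}{n_L}\Big)\\
&-2\re\Big[\overline{\beta_L}\Big(\sum_IM_I-M_L\Big)\Big]+|\beta_L|^2\Big(\sum_In_I-n_L\Big).
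\end{align*}
We sum this identity over $L\in\sC$. The first expression on the right telescopes to $0$, because $M_F=0$ and $M_I=0$ for $I\notin\sC$. In the other two we insert \eqref{rec1} and \eqref{rec2}. Writing
\[
S^2=\sum_{L\in\sC}|m_L|^2\|\Pi_LU_L\|^2<\infty
\]
and using \eqref{errors} and $\sum_L\|\Pi_Lg\|^2\le1$, we arrive at
\[
\sum_{L\in\sC}\ \sum_{I\in\ch(L)}\frac{|M_I-\beta_Ln_I|^2}{n_I}+\frac{\tau S^2}{100}\le2S+C,
\]
where $C$ is an absolute constant. The choice $\tau=1$ shows that $S\lesssim1$. The choice $\tau=0$ then gives \eqref{variance}.
\end{proof}

\subsection{Interaction between different generations}
The next lemma depends only on \eqref{CZ} and the Muckenhoupt condition.

\begin{lemma}\label{cross}
Let $F\in\sD$, and let $G$ range over a family of disjoint subsquares of $F$ in $\sD$. Suppose that $u$ has compact support, $|u|\le\one_{\CC\setminus F}$, and $|h_G|\le\one_{F\setminus G}$. Then
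\[
\sum_G|\langle P_GTu,P_GTh_G\rangle|\lesssim\sigma(F).
\]
\end{lemma}

\begin{proof}
Put $q(J)=\int_{\CC\setminus F}\dist(\zeta,J)^{-2}d\sigma(\zeta)$. By \eqref{smooth2}, the sum in question is
\[
\lesssim\sum_G\sum_{J\in\sJ(G)}\ell(J)^2\mu(J)q(J)\int_{F\setminus G}\frac{d\sigma(\xi)}{\dist(\xi,J)^2}.
\]
The families $\sJ(G)$ are disjoint subsets of $\sJ(F)$, and $\dist(\xi,J)\ge8\ell(J)$ in each integral. It is therefore enough to show that, for every $\xi\in F$,
\begin{equation}\label{pointwise}
\sum_{\substack{J\in\sJ(F)\\ \dist(\xi,J)\ge8\ell(J)}}\frac{\ell(J)^2\mu(J)q(J)}{\dist(\xi,J)^2}\lesssim1.
\end{equation}

Consider first the squares $J$ with $\dist(\xi,J)\ge\dist(J,\partial F)/10$. If $\ell(J)=2^{-s}\ell(F)$, then $\dist(\xi,J)\gtrsim2^{-s/4}\ell(F)$ by goodness, and $q(J)\lesssim2^{s/2}p(F)$ by \eqref{gooddist}. The corresponding term is $\lesssim2^{-s}\mu(J)p(F)$. These terms add up to $O(\mu(F)p(F))$, which is $O(1)$ by \eqref{tail}.

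For each of the remaining squares $J$, the number $\delta=\dist(\xi,\partial F)$ is at least $\frac9{10}\dist(J,\partial F)$. Hence $\dist(\xi,J)\le\delta/9$, and every point of $J$ is within distance less than $\delta/4$ of $\xi$. Let $Q$ be the square with center $\xi$ and side $\delta/2$. Then $J\subset Q\subset F$, and for $\zeta\notin F$ we have
\[
\dist(\zeta,J)\ge\tfrac34|\zeta-\xi|\ge\tfrac12\big(\ell(Q)+|\zeta-\xi|\big).
\]
Thus $q(J)\le4p(Q)$. Moreover, if $z\in J$, then $8\ell(J)\le\dist(\xi,J)\simeq|z-\xi|$. The sum of $\ell(J)^2/\dist(\xi,J)^2$ over the squares $J$ that contain a given point $z$ is therefore $O(1)$. So the remaining terms in \eqref{pointwise} add up to $O(\mu(Q)p(Q))$, which is again $O(1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{main}}
We may assume that $f\ne0$. Choose $F_0\in\sD$ and a dyadic length $\ell_0$ such that $f$ vanishes outside $F_0$ and is constant on the squares of $\sD$ of side $\ell_0$. Note that $f_{F_0}=0$. Let $\sD_0$ be the tree of all squares $I\subset F_0$ in $\sD$ with $\ell(I)\ge\ell_0$ and $\sigma(I)>0$. We have to estimate
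\[
Y=\sum_{I\in\sD_0\setminus\{F_0\}}d_IP_IT\one_I.
\]

\emph{Step 1: Stopping squares.} We construct a family $\sF\subset\sD_0$, beginning with $F_0$. Given $F\in\sF$, let $\alpha_F$ be the largest of the averages $|f|_{F'}$ with $F'\in\sF$ and $F'\supset F$, including $F'=F$. Let $\sF(F)$ consist of the maximal squares $G\subsetneq F$ in $\sD_0$ for which
\[
|f|_G>4\alpha_F\quad\text{or}\quad\|P_GT\one_F\|^2>4\sigma(G).
\]
We add these squares to $\sF$ and continue.

The squares in $\sF(F)$ of either kind have total measure at most $\sigma(F)/4$; for the second kind, this follows from \eqref{gentest}. The sets $F\setminus\bigcup\sF(F)$ are therefore of measure at least $\sigma(F)/2$, and they are disjoint. Since the dyadic maximal function of $f$ is at least $\alpha_F$ on $F$, Doob's inequality gives
\begin{equation}\label{carleson}
\sum_{F\in\sF}\alpha_F^2\sigma(F)\le8\|f\|^2.
\end{equation}

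Let $\sC_F$ be the tree of those squares in $\sD_0$ that are contained in $F$ but in no member of $\sF(F)$. These trees partition $\sD_0$. For $I\in\sC_F$, we have $|f_I|\le4\alpha_F$ and
\[
\|P_IT\one_{F\setminus I}\|\le\|P_IT\one_F\|+\|P_IT\one_I\|\le3\sigma(I)^{1/2}.
\]
Hence Lemma~\ref{telescope} applies to
\[
X_F=\sum_{I\in\sC_F\setminus\{F\}}d_IP_IT\one_{F\setminus I},
\]
and we get
\begin{equation}\label{X}
\sum_{F\in\sF}\|X_F\|^2\lesssim\|f\|^2.
\end{equation}

\emph{Step 2: A decomposition of $Y$.} For $L\in\sD_0$, put
\[
D_L=P_L-\sum_{I\in\ch(L)\cap\sD_0}P_I\quad\text{and}\quad\varphi_L=\sum_{I:\,L\subset I\subsetneq F_0}d_I\one_I.
\]
The $D_L$ are mutually orthogonal projections, and $P_I=\sum_{L\subset I}D_L$. Therefore
\[
Y=\sum_{L\in\sD_0}D_LT\varphi_L.
\]
For $\zeta\in F_0$, the value $\varphi_L(\zeta)$ is the average of $f$ over the smallest square in $\sD$ that contains both $L$ and $\zeta$. If $L\in\sC_F$, then
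\begin{equation}\label{inside}
\one_F\varphi_L=f_L\one_F-\sum_{I:\,L\subset I\subsetneq F}d_I\one_{F\setminus I}.
\end{equation}

For $G\in\sF(F)$, set $h_G=\one_{F\setminus G}\varphi_{\widehat G}$. Since $\widehat G\in\sC_F$, we have $|h_G|\le4\alpha_F$. Also, $\varphi_L=h_G$ on $F\setminus G$ whenever $L\subset G$. It follows that, for $L\in\sC_F$,
\[
\one_{\CC\setminus F}\varphi_L=u_F:=\sum_{G\in\sF:\,F\subset G\subsetneq F_0}h_G.
\]
The terms of this sum are carried by disjoint sets, and the numbers $\alpha_F$ increase as $F$ decreases. Hence $|u_F|\le4\alpha_F\one_{\CC\setminus F}$. We now have $Y=\sum_FZ_F+\sum_FW_F$, where
\[
Z_F=\sum_{L\in\sC_F}D_LT(\one_F\varphi_L)\quad\text{and}\quad W_F=\sum_{G\in\sF(F)}P_GTh_G.
\]

\emph{Step 3: The terms $Z_F$.} By \eqref{inside},
\[
Z_F=\sum_{L\in\sC_F}D_L\big(f_LT\one_F-X_F\big).
\]
Thus $\|Z_F\|\le4\alpha_F\sigma(F)^{1/2}+\|X_F\|$, by \eqref{gentest}. The functions $Z_F$ are mutually orthogonal. So \eqref{carleson} and \eqref{X} give $\|\sum_FZ_F\|\lesssim\|f\|$.

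\emph{Step 4: The terms $W_F$.} Using \eqref{inside} with $L=\widehat G$, we obtain
\[
W_F=\sum_{G\in\sF(F)}P_G\big(f_{\widehat G}\,T\one_{F\setminus G}-X_F\big).
\]
By \eqref{gentest},
\[
\sum_{G\in\sF(F)}\|P_GT\one_{F\setminus G}\|^2\le2\|\one_FT\one_F\|^2+2\sum_{G\in\sF(F)}\|\one_GT\one_G\|^2\le4\sigma(F).
\]
Hence $\|W_F\|\le8\alpha_F\sigma(F)^{1/2}+\|X_F\|$, and so $\sum_F\|W_F\|^2\lesssim\|f\|^2$.

Finally, $W_F$ lies in the range of $P_F$. It is therefore orthogonal to $W_{F'}$ when $F$ and $F'$ are disjoint. Furthermore,
\[
P_F\sum_{F'\supsetneq F}W_{F'}=P_FTu_F.
\]
Consequently,
\[
\Big\|\sum_FW_F\Big\|^2=\sum_F\|W_F\|^2+2\re\sum_F\sum_{G\in\sF(F)}\langle P_GTu_F,P_GTh_G\rangle.
\]
By Lemma~\ref{cross}, the inner sum on the right is $O(\alpha_F^2\sigma(F))$. In view of \eqref{carleson}, we conclude that $\|\sum_FW_F\|\lesssim\|f\|$. This proves Proposition~\ref{main}, and with it Theorems~\ref{th1}, \ref{th2}, and~\ref{th3}. \qed

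\end{document}
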